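\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thmi}{Theorem}
\newtheorem{prop}{Proposition}[chapter]
\newtheorem{main}[prop]{Main theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title{Averages over Riemannian spheres\\
on two-step nilpotent groups and on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\chapter*{Introduction}
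\addcontentsline{toc}{chapter}{Introduction}

This work concerns averages over the spheres of a Riemannian metric when the
radius is not assumed to be small. Such a sphere is in general singular: it has
edges along the cut locus, and its curvature blows up at conjugate points.

We consider two families of spaces: nilpotent Lie groups of step two, with an
arbitrary left-invariant metric, and closed manifolds.

On both we determine the exact range of $p$ for which the spherical maximal
function is bounded on $L^p$. On the groups we also prove the pointwise ergodic
theorem along spheres. The common tool is an estimate for wave fronts which
requires no hypothesis on their caustics.

\subsection*{Ergodic theorems along spheres}

On groups of polynomial growth, the pointwise ergodic theorem holds for averages
over balls \cite{Te,Br}. Much less is known for spheres; we refer to Nevo's
survey \cite{Ne} for this problem. On $\R^n$, the maximal inequality for
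$p>n/(n-1)$ is due to Stein \cite{St} and Bourgain \cite{Bo}, and the ergodic
theorem to Jones \cite{Jo} and Lacey \cite{La}. Simple Lie groups of real rank
one are treated in \cite{NS}.

The literature on nilpotent groups deals with the dilates of one smooth surface.
This may be a sphere of the first layer \cite{NT,MS,NaT,RS}, or the Kor\'anyi
sphere (see for instance \cite{Co,Sr}). Riemannian spheres are not smooth, and
they are not dilates of one another. To our knowledge, neither the maximal
inequality nor the ergodic theorem has been established for them on any
non-abelian nilpotent group, even the three-dimensional Heisenberg group.

\paragraph{Our results.}
We settle both questions for every simply connected group of step two and every
left-invariant Riemannian metric. The answer is positive exactly when
$p>n/(n-1)$, where $n$ is the topological dimension. Groups of higher step are
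not covered, because our bound on the covectors of minimizing geodesics is
specific to step two.

\subsection*{Geodesic spheres beyond the injectivity radius}

Below the injectivity radius, geodesic spheres have non-vanishing rotational
curvature, and Stein's theorem extends to them by Fourier integral methods
\cite{So,SS,MSS}. The recent estimates of \cite{GLRS} for geodesic spheres are
stated under the same restriction on the radius.

\paragraph{Our results.}
We remove the restriction on every smooth closed manifold of dimension
$n\geq3$, with no loss in the range of $p$. The spheres carry their area
measure. We do not treat surfaces.

\subsection*{Wave fronts}

A sphere is a part of the wave front issued from its centre. The area element of
the front vanishes on the caustic. This allows one integration by parts along
the front in which no Jacobian is ever inverted, and one turns out to be enough.

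Several classical devices surround this computation. We use an angular
decomposition in the manner of \cite{SSS}, and Yomdin's idea of replacing a
smooth function by Taylor polynomials on short intervals \cite{Yo}. The scales
are summed by the bootstrap argument of Nagel, Stein and Wainger \cite{NSW}, in
the form due to Christ that appears in \cite{Car}. The ergodic theorem uses
Calder\'on's transference \cite{Cal}.

\section*{Plan of the text and statements}

\paragraph{Plan.}
Chapter~\ref{ch:gen} fixes conventions and describes the rescalings of a group
of step two. Chapter~\ref{ch:front} contains the estimate for wave fronts. We
apply it to spheres in Chapter~\ref{ch:sph} and to group actions in
Chapter~\ref{ch:erg}. Two lemmas of real analysis are placed in the appendix.

\paragraph{Statements.}
Throughout, $n\geq3$, $S(x,r)$ is the set of points at distance $r$ from $x$,
and $\Hc^{n-1}$ is the Riemannian Hausdorff measure.

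\subsection*{Nilpotent groups}

Let $N$ be a connected, simply connected nilpotent Lie group of step two and
dimension $n$, with a left-invariant Riemannian metric. Let $\sigma_r$ be the
restriction of $\Hc^{n-1}$ to $S(e,r)$, normalized to have mass $1$. Put
\[
\Ac f(x)=\sup_{r>0}\int |f(xy)|\,d\sigma_r(y).
\]
By an action we mean a measure-preserving Borel action of $N$ on a standard
probability space $\Omega$. For a measure $\nu$ on $N$ and a Borel function $F$
on $\Omega$, we write $\nu F(\varpi)=\int F(y^{-1}\varpi)\,d\nu(y)$.

\begin{thmi}[Spheres of a two-step group]\label{thm:N}
Let $1\leq p<\infty$.
\begin{itemize}
\item[a)] $\Ac$ is bounded on $L^p(N)$ if and only if $p>n/(n-1)$.
\item[b)] If $p>n/(n-1)$, then for every action and every $F\in L^p(\Omega)$,
\[
\big\|\sup_{r>0}\sigma_r|F|\,\big\|_p\leq C\|F\|_p .
\]
As $r\to\infty$, $\sigma_rF$ converges almost everywhere and in $L^p$ to the
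conditional expectation of $F$ on the invariant sets.
\item[c)] There are an action and a function $0\leq F\in L^{n/(n-1)}(\Omega)$
such that $\limsup_{r\to\infty}\sigma_rF=\infty$ almost everywhere.
\end{itemize}
\end{thmi}

\subsection*{Closed manifolds}

On a smooth closed connected Riemannian manifold $M$ of dimension $n$, put
\[
\Ac f(x)=\sup_{r>0}\ r^{1-n}\int_{S(x,r)}|f|\,d\Hc^{n-1}.
\]

\begin{thmi}[Geodesic spheres of all radii]\label{thm:M}
$\Ac$ is bounded on $L^p(M)$ if and only if $p>n/(n-1)$.
\end{thmi}

\subsection*{Contact families}

A \emph{contact family} is a smooth map
$\Phi:(x,\omega,t,\pi)\mapsto(y,\eta)$ from an open subset $\mathcal U$ of
$\R^n\times\Sph\times\R\times\R^l$ to $\R^n\times\Sph$ such that, for fixed
$(t,\pi)$, it is a local diffeomorphism and
\[
\eta\cdot dy=c\ \omega\cdot dx,\qquad c>0 .
\]
Here $\pi$ is an auxiliary parameter. The flow of a Hamiltonian which is
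homogeneous of degree $1$ in the covector gives such a family, since it commutes
with dilations of the covector and preserves the Liouville form.

The front issued from $x$ is the image of $\omega\mapsto y$. Let $\Jac\geq0$ be
the $(n-1)$-dimensional Jacobian of this map. For
$a\in C_c^\infty(\mathcal U)$, set
\[
A_tf(x)=\int_{\Sph} f(y)\,a\,\Jac\,d\omega .
\]
Let $f=\sum P_\lambda f$, $\lambda=1,2,4,\dots$, be a Littlewood--Paley
decomposition. The spectrum of $P_\lambda f$ lies in
$\{\lambda/2\leq|\xi|\leq2\lambda\}$, or in $\{|\xi|\leq2\}$ if $\lambda=1$.

\begin{thmi}[Wave fronts]\label{thm:front}
Let $n/(n-1)<p\leq2$ and $0<s<\min(n/p'-1,\,1/p')$. Then, uniformly in $\pi$,
\[
\big\|\sup_t|A_tf|\,\big\|_p\leq C\sum_\lambda\lambda^{-s}\|P_\lambda f\|_p
\leq C'\|f\|_p .
\]
\end{thmi}

\chapter{Generalities}\label{ch:gen}

We first collect some facts on maximal functions and on dyadic partitions. We
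then place all the rescalings of $N$ in one compact family. We write $m=n-1$
and $1/p+1/p'=1$.

\section{Maximal functions}\label{sec:conv}

All functions are Borel. The suprema we consider then have analytic superlevel
sets, so they are measurable for the completed measure.

Suppose that the maximal operator of a family of positive measures satisfies an
$L^p$ inequality on $C_c^\infty$. By monotone convergence, the inequality holds
for non-negative lower semicontinuous functions. By the Vitali--Carath\'eodory
theorem, it holds for all Borel functions. In particular, changing $f$ on a null
set changes the maximal function only on a null set. An estimate for signed
measures dominated by this family extends from $C_c^\infty$ to $L^p$ by density.

\section{Cancellation and dyadic partitions}\label{sec:dyadic}

Let $M$ be a complete Riemannian manifold. Balls are closed.

\begin{defi}
Let $|g|\leq h\in L^p(M)$. We say that $g$ \emph{cancels at scale $\rho$ with
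majorant $h$} if
\[
\Big|\int g\psi\Big|\leq\int h(z)\osc_{B(z,\rho)}\psi\ dz
\qquad\text{for all }\psi\in C_c(M).
\]
\end{defi}

We shall meet two examples.
\begin{itemize}
\item If $g$ has integral zero on each member of a countable partition into
sets of diameter at most $\rho$, it cancels at scale $\rho$ with majorant $|g|$.
\item On $N$, the function $g(x)=g_0(xz)-g_0(x)$ cancels at scale $d(e,z)$ with
majorant $|g_0(x)|+|g_0(xz)|$.
\end{itemize}

Assume now that the volume is doubling. By Christ's construction \cite{Ch}, in
the version of \cite{HK}, there are Borel partitions $\mathcal D_k$ of $M$,
$k\in\Z$, with the following properties. The partition $\mathcal D_k$ refines
$\mathcal D_{k+1}$. Each member of $\mathcal D_k$ has diameter $\lesssim2^k$ and
contains a ball of radius $\gtrsim2^k$.

Let $E_k$ be the operator of averaging on the members of $\mathcal D_k$, and
$\Delta_k=E_k-E_{k+1}$. For $1<p<\infty$, the inequalities of Doob and
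Burkholder read
\begin{equation}\label{eq:mart}
\big\|\sup_kE_k|f|\,\big\|_p+
\Big\|\Big(\sum_k|\Delta_kf|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p .
\end{equation}

\section{Groups of step two}\label{sec:two}

\subsection{Rescaling}

Let $\Zc$ be the derived algebra of the Lie algebra of $N$, and $\Vc$ its
orthogonal complement. We identify $N$ with $\Vc\oplus\Zc=\R^n$ through the
exponential map and an orthonormal basis. Haar measure is Lebesgue measure.

Let $N_\beta$ be $\R^n$ with the product $x+y+\frac\beta2[x,y]$. For $\kappa>0$
we give it the left-invariant metric equal to $|X|^2+\kappa^{-2}|Z|^2$ at the
origin. To each $k\in\Z$ we attach
\[
\begin{array}{lll}
(\beta,\kappa)=(1,2^{-k}),&\delta_k(X+Z)=2^kX+4^kZ,&\text{if }k\geq0,\\[2pt]
(\beta,\kappa)=(2^k,1),&\delta_k(X+Z)=2^k(X+Z),&\text{if }k<0,
\end{array}
\]
and we call $d_k$ the corresponding distance on $N_\beta$. Then
$\delta_k:N_\beta\to N$ is an isomorphism, and
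$d(\delta_kx,\delta_ky)=2^kd_k(x,y)$.

The unit-speed geodesics come from the flow of the Hamiltonian $H$ given by
\[
H(x,\xi)^2=\sum_i\Big(\xi\cdot\big(X_i+\tfrac\beta2[x,X_i]\big)\Big)^2
+\kappa^2|\xi_\Zc|^2,
\]
where $(X_i)$ is an orthonormal basis of $\Vc$. The flow preserves $H$ and
$\xi_\Zc$, commutes with left translations, and exists for all times. It is
smooth on $\{H>0\}$, jointly in $(\beta,\kappa)\in\R^2$. This includes the
values $\beta=0$ and $\kappa=0$.

\subsection{Minimizing geodesics}

As $\kappa\to0$, the level set $\{H(0,\cdot)=1\}$ becomes unbounded. The next
lemma shows that only a bounded part of it matters. It is a uniform version of
the Lipschitz regularity of sub-Riemannian distances of step two \cite{AL}.

\begin{lem}[Vertical Lipschitz bound]\label{lem:vert}
There is $C_1$ such that, for all $k\geq0$, $x\in\R^n$ and $Z\in\Zc$,
\[
d_k(0,x+Z)^2\leq d_k(0,x)^2+C_1|Z| .
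\]
\end{lem}

\begin{proof}
Consider a path on $[0,1]$ issued from $0$, with left-invariant velocity
$U+W\in\Vc\oplus\Zc$, and put $X(t)=\int_0^tU$. Its endpoint and its energy are
\[
X(1)+\int_0^1W+\frac12\int_0^1[X,U]
\qquad\text{and}\qquad\int_0^1|U|^2+\kappa^{-2}|W|^2 .
\]
Choose a path ending at $x$ with the least energy, namely $d_k(0,x)^2$.

Let $L=2\dim\Vc+1$. By linear algebra, there is
$\zeta(t)=\sum_{l=1}^Lc_le^{2\pi\mathrm ilt}$ with $\sum|c_l|^2=1$ and
$\int\zeta U=\int\zeta X=0$. For $i\neq j$, put
$V=(\operatorname{Re}\zeta)X_i+(\operatorname{Im}\zeta)X_j$ and
$Y(t)=\int_0^tV$. Then $Y(1)=0$ and
\[
\int U\cdot V=0,\qquad\int[Y,U]=\int[X,V]=0,\qquad
\frac12\int[Y,V]=\sum_l\frac{|c_l|^2}{4\pi l}\ [X_i,X_j].
\]
Replace $U$ by $U+\sqrt\tau\,V$, with $\tau>0$. The energy increases by $\tau$,
and the endpoint moves by $\tau q[X_i,X_j]$, where $q\geq1/(4\pi L)$.
Exchanging $i$ and $j$ changes the sign. These brackets span $\Zc$, so a bounded
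number of such steps proves the lemma.
\end{proof}

\begin{cor}\label{cor:geom}
The following hold with constants independent of $k$.
\begin{itemize}
\item[a)] The unit ball of $d_k$ at $0$ lies between two fixed Euclidean balls
centred at $0$. A ball of radius $\rho\leq1$ with centre in a fixed bounded set
has Euclidean diameter $\lesssim\rho$.
\item[b)] Let $k\geq0$. If the geodesic with initial covector $(0,\xi)$,
$H(0,\xi)=1$, minimizes on $[0,t]$, then $t|\xi_\Zc|\leq C_1$.
\item[c)] Let $k\in\Z$. If $|\omega|=1$ and the geodesic with initial covector
$(0,\omega)$ minimizes on $[0,1]$, then $H(0,\omega)\geq c_1:=(1+C_1)^{-1}$.
\end{itemize}
\end{cor}

\begin{proof}
a) We have $d_k(0,X+Z)^2\leq|X|^2+C_1|Z|$ if $k\geq0$, and $d_k(0,x)\leq|x|$ if
$k<0$. This gives the inner ball. The other assertions follow from the endpoint
formula, with bracket $\beta[\cdot,\cdot]$, because $\beta,\kappa\leq1$.

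b) Near the midpoint of the geodesic, $d_k(0,\cdot)^2$ is smooth. Its
differential at the midpoint is $t$ times the covector of the geodesic. Now use
Lemma~\ref{lem:vert} and the conservation of $\xi_\Zc$.

c) For $k<0$ we have $H(0,\omega)=1$. For $k\geq0$, part b) gives
$1\leq|\omega_\Vc|+|\omega_\Zc|\leq(1+C_1)H(0,\omega)$.
\end{proof}

By a), the volume of $B(e,2^k)$ in $N$ is comparable to $\det\delta_k$. Hence
$N$ is doubling.

\chapter{Maximal function of a wave front}\label{ch:front}

This chapter proves Theorem~\ref{thm:front}. By Section~\ref{sec:conv}, it is
enough to establish the following statement.

\begin{main}[One frequency]\label{main}
Let $p$ and $s$ be as in Theorem~\ref{thm:front}. If $f=P_\lambda f_0$ with
$f_0$ in the Schwartz class, then
$\|\sup_t|A_tf|\,\|_p\lesssim\lambda^{-s}\|f\|_p$.
\end{main}

\section{Notation and outline of the proof}

\subsection{Local coordinates}

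By a finite partition of unity, we may assume that $\supp a$ is small. For each
$(t,\pi)$, the map $\Phi$ is then a bi-Lipschitz diffeomorphism near the support.
It and its inverse have uniformly bounded derivatives. We omit $\pi$ from now
on, and often $t$.

Rotate the variables $x$ and $y$, separately, so that $\omega$ and $\eta$ are
positive multiples of $(u,1)$ and $(v,1)$, with $u,v\in\R^m$ and
$|u|,|v|\leq1$. Writing $x=(x',x_n)$, the contact condition becomes
\begin{equation}\label{eq:contact}
dy_n+v\cdot dy'=c\,(dx_n+u\cdot dx'),\qquad c\approx1 .
\end{equation}
In particular $\partial_{u_j}y_n=-v\cdot\partial_{u_j}y'$. Put
$J=\det(\partial y'/\partial u)$. Then
$\Jac\,d\omega=(1+|v|^2)^{1/2}|J|\,du$. After modifying $a$, we have
\[
A_tf(x)=\int a\,|J|\,f(y)\,du .
\]

Let $\tilde J(y,v)$ be the function $J$ expressed in the variables $(y,v)$. We
multiply $J$ and $\tilde J$ by cutoffs equal to $1$ near $\supp a$ and near its
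image. They are then defined everywhere, with bounded derivatives.

\subsection{Elementary operators}

Let $\lambda^{1/2}\leq\mu\leq4\lambda$ and $\theta=\mu/\lambda$. Note that
$\mu^{-1}\leq\theta\leq4$. We introduce the weights
\[
w(x,u)=\frac1\theta+\frac{\mu|\nabla_uJ|}{(1+\mu|J|)^2},\qquad
\tilde w(y,v)=\frac1\theta+\frac{\mu|\nabla_v\tilde J|}{(1+\mu|\tilde J|)^2}.
\]
Both lie between $1/4$ and $C\mu$. Let $B\subset\R^m$ be a ball of radius
$\rho$, with $\theta\lesssim\rho\lesssim1$. Lemma~\ref{lem:yomdin} gives, for
all $\eps>0$, $x$ and $y$,
\begin{equation}\label{eq:mean}
\int_Bw(x,u)\,du+\int_B\tilde w(y,v)\,dv
\lesssim_\eps\lambda^\eps\theta^{-1}\rho^m .
\end{equation}

For a kernel $K$ on $\R^n$, we average $f$ over a plate normal to $(v,1)$:
\[
\Pi_Kf(y,v)=\int f(y+z_v)K(z)\,dz,\qquad
z_v=\Big(\frac{z'}\mu,\ \frac{z_n}\lambda-\frac{v\cdot z'}\mu\Big).
\]
For fixed $v$, this is the Fourier multiplier
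\[
\check K\Big(\frac{\xi'-\xi_nv}\mu,\frac{\xi_n}\lambda\Big),\qquad
\text{where }\check K(\zeta)=\int K(z)e^{\mathrm i\zeta\cdot z}dz .
\]
Put $D_i=\partial_{y_i}-v_i\partial_{y_n}$ for $i\leq m$. For $K$ in the
Schwartz class, integration by parts in $z$ gives
\begin{equation}\label{eq:der}
D_i\Pi_K=-\mu\,\Pi_{\partial_iK},\qquad
\partial_{y_n}\Pi_K=-\lambda\,\Pi_{\partial_nK},\qquad
\partial_{v_i}\Pi_K=\theta^{-1}\Pi_{z_i\partial_nK}.
\end{equation}

\begin{defi}
An \emph{elementary operator of type $(\lambda,\mu)$} is
\[
T_tf(x)=\int b(x,u,t)\,\Pi_Kf(y,v)\,du ,
\]
where $\check K\in C_c^\infty$, and $b$ is smooth, supported in $\supp a$, and
satisfies, for every multi-index $\gamma$,
\begin{equation}\label{eq:ampl}
|\partial^\gamma_{x,t}b|\leq C_\gamma\,\mu^{|\gamma|-1}
\min\big(w(x,u),\tilde w(y,v)\big).
\end{equation}
\end{defi}

The constants $C_\gamma$, and the finitely many kernels $K$ that occur, will be
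independent of $\lambda$ and $\mu$.

\subsection{Outline}

Theorem~\ref{main} rests on two propositions.

\begin{prop}[Decomposition]\label{prop:dec}
$A_tf$ is the sum of a bounded number of terms $T_tf$ of type $(\lambda,\mu)$
for each dyadic $\mu\in[\lambda^{1/2},4\lambda]$, and of a remainder bounded
pointwise by $C\lambda^{-1}\int|a\,f(y)|\,du$.
\end{prop}

\begin{prop}[Norm of an elementary operator]\label{prop:norm}
Let $1\leq p\leq2$ and $\eps>0$. If $f$ has spectrum in
$\{\lambda/4\leq|\xi|\leq4\lambda\}$, then, uniformly in $t$,
\[
\|T_tf\|_p\lesssim_\eps\lambda^\eps(\mu\theta)^{-1}\theta^{2m/p'}\|f\|_p .
\]
\end{prop}

Let us assume them for the moment and prove Theorem~\ref{main}. For a compactly
supported smooth function $F$ of $t$,
\begin{equation}\label{eq:sob}
\sup_t|F|^p\leq p\int|F|^{p-1}|\partial_tF|\,dt .
\end{equation}
Apply this to $F=af(y)$ and integrate in $(x,u)$. The change of variables
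$\Phi$ and Bernstein's inequality give
\[
\Big\|\sup_t\int|a\,f(y)|\,du\Big\|_p\lesssim\lambda^{1/p}\|f\|_p .
\]
This settles the case of bounded $\lambda$. It also shows that the remainder in
Proposition~\ref{prop:dec} contributes $O(\lambda^{-1/p'})\|f\|_p$.

Let $T_t$ be elementary. By \eqref{eq:der} and \eqref{eq:ampl},
$\lambda^{-1}\partial_tT_t$ is a finite sum of elementary operators of the same
type. Since $\mu\theta=\lambda\theta^2$, inequality \eqref{eq:sob} and
Proposition~\ref{prop:norm} yield
\[
\big\|\sup_t|T_tf|\,\big\|_p
\lesssim\lambda^{\eps-1/p'}\,\theta^{2m/p'-2}\,\|f\|_p .
\]
The factor on the right is monotone in $\theta$. It is comparable to
$\lambda^{\eps+1-n/p'}$ at $\theta=\lambda^{-1/2}$, and to $\lambda^{\eps-1/p'}$
at $\theta=4$. There are $O(\log\lambda)$ values of $\mu$, so the theorem follows
for $\eps$ small.

\section{Decomposition of $A_t$}

We prove Proposition~\ref{prop:dec}. The idea is to regularize $f$ and $|J|$ at
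the same scale $1/\mu$.

Choose $\check K_0(\zeta)=\varphi(\zeta')\varphi_1(\zeta_n)$ in $C_c^\infty$,
with $\varphi=1$ for $|\zeta'|\leq1$ and $\varphi_1=1$ on $[-2,2]$. Let $G_\mu$
be $\Pi_{K_0}f$, formed with the parameter $\mu$. Then $G_{4\lambda}(y,v)=f(y)$.

With the parameter $\mu$, we also have $G_{\mu/2}=\Pi_{K_1}f$, where
$\check K_1(\zeta)=\check K_0(2\zeta',\zeta_n)$. The difference
$\check K_0-\check K_1$ vanishes for $|\zeta'|\leq1/2$. Therefore
\begin{equation}\label{eq:div}
G_\mu-G_{\mu/2}=\mu^{-1}\sum_{i=1}^mD_i\Pi_{K^i}f,\qquad
\check K^i=-\mathrm i\,\frac{\zeta_i}{|\zeta'|^2}\,(\check K_0-\check K_1)
\in C_c^\infty .
\end{equation}

Let $\tau$ be smooth on $\R$, with $\tau(r)=\operatorname{sign}r$ for
$|r|\geq1$, and put
\[
S_\mu=\int a\,J\,\tau(\mu J)\,G_\mu(y,v)\,du .
\]
If $\mu_0$ is the dyadic number in $[\lambda^{1/2},2\lambda^{1/2})$, then
\[
A_tf=S_{\mu_0}+\sum_{\mu_0<\mu\leq4\lambda}(S_\mu-S_{\mu/2})
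+\int a\big(|J|-J\tau(4\lambda J)\big)f(y)\,du .
\]
The last term is the required remainder. The first is elementary, because
$\mu_0\theta\approx1$ and its amplitude has derivatives $O(\mu_0^{|\gamma|})$.
For the others, write
\[
S_\mu-S_{\mu/2}=\int aJ\big(\tau(\mu J)-\tau(\mu J/2)\big)G_{\mu/2}\,du
+\int a\,\tau(\mu J)\,J\,(G_\mu-G_{\mu/2})\,du .
\]
The first amplitude has the form $\mu^{-1}a\,\psi(\mu J)$ with
$\psi\in C_c^\infty(\R)$. It satisfies \eqref{eq:ampl}.

\paragraph{Integration by parts along the front.}
It remains to treat the second integral. Let $(\alpha_{ji})$ be the adjugate of
the matrix $\partial y'/\partial u$, and put
$W_i=\sum_j\alpha_{ji}\partial_{u_j}$. These vector fields are smooth, even on
the caustic. They satisfy $W_iy_l=J\delta_{il}$ for $l\leq m$, and
$W_iy_n=-Jv_i$ by \eqref{eq:contact}. Hence, for any smooth function $Q(y,v)$,
\begin{equation}\label{eq:chain}
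W_i[Q(y,v)]=J\,D_iQ+(W_iv)\cdot\nabla_vQ .
\end{equation}
It follows that
\[
\int a\,\tau(\mu J)\,J\,D_iQ\,du
=-\int\dv_u\big(a\,\tau(\mu J)W_i\big)\,Q\,du
-\int a\,\tau(\mu J)\,(W_iv)\cdot\nabla_vQ\,du .
\]
In view of \eqref{eq:div}, we take $Q=\mu^{-1}\Pi_{K^i}f$. By \eqref{eq:der}, we
obtain integrals $\int b\,\Pi_Kf\,du$ in which $-b$ is one of
\[
\mu^{-1}\tau(\mu J)\dv_u(aW_i),\qquad
(\mu\theta)^{-1}a\,\tau(\mu J)\,W_iv_j,\qquad
a\,\tau'(\mu J)\,W_iJ .
\]
The first two satisfy \eqref{eq:ampl}, since $w,\tilde w\geq\theta^{-1}$.

The third is supported where $|\mu J|\leq1$. We have
$|W_iJ|\lesssim|\nabla_uJ|$. Formula \eqref{eq:chain} with $Q=\tilde J$ also
gives $|W_iJ|\lesssim|J|+|\nabla_v\tilde J|$. On this support, therefore,
\[
|W_iJ|\lesssim\mu^{-1}\min(w,\tilde w).
\]
Now apply $\partial_{x,t}^\gamma$. The term in which $W_iJ$ is not
differentiated is $O(\mu^{|\gamma|}|W_iJ|)$, and all the others are
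$O(\mu^{|\gamma|-1})$. So \eqref{eq:ampl} holds again, and
Proposition~\ref{prop:dec} is proved.

\section{Estimates for elementary operators}

We prove Proposition~\ref{prop:norm}, for a fixed $t$. Compose $T=T_t$ with a
smooth multiplier equal to $1$ on the given annulus and supported in
$\{\lambda/8\leq|\xi|\leq8\lambda\}$. By interpolation, it suffices to treat
$p=1$ and $p=2$ for functions with spectrum in this larger annulus.

\subsection{The case $p=1$}

This case follows from the next lemma with $\rho\approx1$.

\begin{lem}[Schur's test]\label{lem:schur}
Suppose that $|b|\lesssim\mu^{-1}\min(w,\tilde w)$. Suppose also that, on
$\supp b$, each of $u$ and $v$ stays in a ball of radius $\rho$, where
$\theta\lesssim\rho\lesssim1$. Then, for any measurable kernel $K$, the norm of
$T$ on $L^1$, on $L^\infty$, and hence on $L^2$, is
\[
\lesssim_\eps\lambda^\eps(\mu\theta)^{-1}\rho^m\int(1+|z|)^3|K(z)|\,dz .
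\]
\end{lem}

\begin{proof}
The bound on $L^\infty$ is immediate from \eqref{eq:mean}. For $L^1$, let $B$ be
the ball containing $v$. Change variables from $(x,u)$ to $(y,v)$, and then
translate $y$. This gives
\[
\|Tf\|_1\lesssim\mu^{-1}\iint|f(y)|\,|K(z)|\int_B\tilde w(y-z_v,v)\,dv\,dz\,dy .
\]
Since $|z_v|\lesssim|z|/\mu$, the translation changes $\mu\tilde J$ and
$\mu\nabla_v\tilde J$ by $O(|z|)$. Hence
$\tilde w(y-z_v,v)\lesssim(1+|z|)^3\tilde w(y,v)$, and \eqref{eq:mean} applies.
\end{proof}

\subsection{The case $p=2$}

We must gain a factor $\theta^m$. Put $R=\lambda^\eps$. As $\eps$ is arbitrary,
we may lose any fixed power of $R$. If $\theta\geq R^{-2}$, or if $\lambda$ is
bounded, Lemma~\ref{lem:schur} is enough. So let $\theta<R^{-2}$ and let
$\lambda$ be large. We call a term \emph{negligible} if its $L^2$ norm is
$O(\lambda^{-L})\|f\|_2$ for every $L$.

Take smooth partitions of unity $\chi_i(x)$ and $\chi_j(u)$ adapted to grids of
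mesh $\theta$. Let $T_{ij}$ have amplitude $b\chi_i\chi_j$. This amplitude still
satisfies \eqref{eq:ampl}, because $\theta^{-1}\leq\mu$. There are
$O(\lambda^n)$ non-zero pieces.

On the support of one piece, $u,y,v,c$ are within $O(\theta)$ of constants
$u_j,y_{ij},v_{ij},c_{ij}$. As $\Phi$ is bi-Lipschitz, a ball of radius $\theta$
contains $O(1)$ of the points $(y_{ij},v_{ij})$. The frequencies $\xi$ of $f$
which contribute to $T_{ij}f$ satisfy
\begin{equation}\label{eq:sector}
\xi=\xi_n(v_{ij},1)+O(\mu),\qquad|\xi_n|\approx\lambda .
\end{equation}

\paragraph{Orthogonality of the outputs.}
Fix such a frequency $\xi$, and put $\zeta_0=\xi_nc_{ij}(u_j,1)$. By
\eqref{eq:contact}, and since $\lambda\theta=\mu$, we have on the support of the
piece
\[
\nabla_x(\xi\cdot y)=\xi_n\,c\,(u,1)+O(\mu)=\zeta_0+O(\mu).
\]
The higher derivatives of $\xi\cdot y$ are $O(\lambda)$, and $\lambda\leq\mu^2$.
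Therefore the compactly supported function
\[
x\longmapsto e^{\mathrm i(\xi\cdot y-\zeta_0\cdot x)}\,b\,\chi_i\chi_j\,
\check K\Big(\frac{\xi'-\xi_nv}\mu,\frac{\xi_n}\lambda\Big)
\]
has derivatives $O(\mu^{|\gamma|})$. The Fourier transform of
$T_{ij}(e^{\mathrm i\xi\cdot y})$ is thus $O((1+|\zeta-\zeta_0|/\mu)^{-L})$ for
every $L$.

Integrate against $\hat f(\xi)$, using
$\|\hat f\|_1\lesssim\lambda^{n/2}\|f\|_2$ and $R\mu\leq\lambda/R$. Up to a
negligible term, the spectrum of $T_{ij}f$ lies in
\[
\{\zeta:\ |\zeta_n|\geq\lambda/C,\quad|\zeta'-\zeta_nu_j|\leq CR\mu\}.
\]
A point belongs to $O(R^m)$ of these sets as $j$ varies. The supports of the
$\chi_i$ have bounded overlap. Consequently,
\begin{equation}\label{eq:out}
\|Tf\|_2^2\lesssim R^m\sum_{i,j}\|T_{ij}f\|_2^2+O(\lambda^{-L})\|f\|_2^2 .
\end{equation}

\paragraph{Orthogonality of the inputs.}
For $q\in\theta\Z^m$ with $|q|\leq2$, let $\hat f_q$ be the restriction of
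$\hat f$ to $\{|\xi'-\xi_nq|\leq C\mu\}$. On the support of $\hat f_q$ we have
$|\xi_n|\approx\lambda$. It follows that $\sum_q\|f_q\|_2^2\lesssim\|f\|_2^2$.

Let $q=q(i,j)$ be a point of the grid nearest to $v_{ij}$. If $C$ is large
enough, \eqref{eq:sector} shows that $T_{ij}f=T_{ij}f_q$.

Split $K$ into its restrictions to $|z|\leq R$ and to $|z|>R$. The first part
involves the values of $f_q$ only on the ball $B_{ij}=B(y_{ij},CR\theta)$,
because $1/\mu\leq\theta$. Lemma~\ref{lem:schur}, with $\rho\approx\theta$,
applies to both parts and gives
\[
\|T_{ij}f\|_2\lesssim R\,(\mu\theta)^{-1}\theta^m\|f_q\|_{L^2(B_{ij})}
+O(\lambda^{-L})\|f\|_2 .
\]
For a fixed $q$, the balls $B_{ij}$ have overlap $O(R^n)$. Substituting in
\eqref{eq:out}, we find
\[
\|Tf\|_2\lesssim R^{n+1}(\mu\theta)^{-1}\theta^m\|f\|_2 .
\]
This completes the proofs of Proposition~\ref{prop:norm} and of
Theorem~\ref{thm:front}.

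\chapter{The spherical maximal function}\label{ch:sph}

We now prove Theorem~\ref{thm:N}.a) and Theorem~\ref{thm:M}. Here $M$ is either
$N$ or a closed manifold, and $p,s$ are as in Theorem~\ref{thm:front}. We use
two propositions.

\begin{prop}[One scale]\label{prop:one}
There are positive measures $\nu_{k,t,x}$, for $k\in\Z$, $t\in[1,2]$ and
$x\in M$, of mass $O(1)$ and supported in $B(x,2^{k+1})$, such that the
operators
\[
\Ac_kg(x)=\sup_{1\leq t\leq2}\Big|\int g\,d\nu_{k,t,x}\Big|
\]
have the following properties, uniformly in $k$.
\begin{itemize}
\item[a)] $\Ac f\lesssim\sup_k\Ac_k|f|$.
\item[b)] $\|\Ac_kg\|_p\lesssim\|g\|_p$.
\item[c)] $\|\Ac_kg\|_p\lesssim(2^{-k}\rho)^s\|h\|_p$ if $g$ cancels at scale
$\rho$ with majorant $h$.
\end{itemize}
\end{prop}

\begin{prop}[Sum over the scales]\label{prop:sum}
For such measures, $f\mapsto\sup_k\Ac_k|f|$ is bounded on $L^p(M)$.
\end{prop}

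Together they bound $\Ac$ for $n/(n-1)<p\leq2$. Interpolation with $L^\infty$
gives the larger exponents. The remaining exponents are excluded in
Section~\ref{sec:sharp}.

\section{Sum over the scales}

We prove Proposition~\ref{prop:sum}. By monotone convergence and
Section~\ref{sec:conv}, we may restrict $(k,t)$ to a finite set $\Lambda$,
provided the bound does not depend on $\Lambda$. (For continuous $f$, the
averages constructed below are continuous in $t$.) Let $B$ be the norm on $L^p$
of the restricted maximal operator. It is finite by b).

For $0\leq f\in C_c(M)$, we have
\[
f=E_kf+\sum_{j\geq1}\Delta_{k-j}f,
\]
with uniform convergence. By doubling, $\Ac_kE_kf$ is at most a constant times
the Hardy--Littlewood maximal function of $f$.

For $j\geq1$, consider the linear operator
\[
L_j:(g_k)_k\longmapsto
\Big(\int\Delta_{k-j}g_k\,d\nu_{k,t,x}\Big)_{(k,t)\in\Lambda}.
\]
The function $\Delta_{k-j}g_k$ cancels at scale $C2^{k-j}$. By c), $L_j$ maps
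$L^p(\ell^p)$ to $L^p(\ell^\infty)$ with norm $O(2^{-sj})$. By positivity of the
measures and Doob's inequality, it maps $L^p(\ell^\infty)$ to itself with norm
$O(B)$. By interpolation, it maps $L^p(\ell^2)$ to $L^p(\ell^\infty)$ with norm
$O(2^{-sjp/2}B^{1-p/2})$.

Take $g_k=\Delta_{k-j}f$, so that $\Delta_{k-j}g_k=g_k$. Use \eqref{eq:mart} and
sum in $j$. We obtain $B\leq C+CB^{1-p/2}$, with $C$ independent of $\Lambda$.
This bounds $B$.

\section{One scale}

We prove Proposition~\ref{prop:one}. The estimates come from the following
consequence of Theorem~\ref{thm:front}.

\begin{lem}[Estimate in a chart]\label{lem:chart}
Let $O\subset\R^n$ be a bounded chart of a Riemannian manifold. Let
$\chi\in C_c^\infty(O)$ equal $1$ at all the values of $y$ on $\supp a$. Suppose
that:
\begin{itemize}
\item up to a constant factor, the volume has a density $\phi\approx1$ on $O$,
with bounded gradient;
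\item for $\rho\leq\rho_0$, each ball of radius $\rho$ which meets $\supp\chi$
lies in $O$ and has Euclidean diameter $O(\rho)$.
\end{itemize}
Then $\|\sup_t|A_tg|\,\|_p\lesssim\|g\|_{L^p(O)}$. If $g$ cancels at scale
$\rho$ with majorant $h$, then also
\[
\big\|\sup_t|A_tg|\,\big\|_p\lesssim\rho^s\|h\|_{L^p(O)} .
\]
The norms refer to Lebesgue measure.
\end{lem}

\begin{proof}
We have $A_tg=A_t(\chi g)$. This gives the first estimate, and the second when
$\rho>\rho_0$. Let $\rho\leq\rho_0$, and let $K_\lambda$ be the kernel of
$P_\lambda$. Test $g$ against $\psi(z)=\chi(z)K_\lambda(y-z)/\phi(z)$. When
$\lambda\rho\leq1$,
\[
\osc_{B(z,\rho)}\psi\lesssim
\lambda\rho\ \lambda^n(1+\lambda|y-z|)^{-n-1}\,\mathbf 1_O(z).
\]
Hence $\|P_\lambda(\chi g)\|_p\lesssim\min(1,\lambda\rho)\|h\|_{L^p(O)}$.
Finally, $\sum_\lambda\lambda^{-s}\min(1,\lambda\rho)\lesssim\rho^s$, since
$0<s<1$.
\end{proof}

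\subsection{Case of a closed manifold}

If $2^k$ exceeds the diameter of $M$, take $\nu_{k,t,x}=0$. Otherwise, consider
the map $\omega\mapsto\exp_x(2^kt\omega)$ on the unit sphere of $T_xM$. Let
$\nu_{k,t,x}$ be the image of $2^{-km}j\,d\omega$ under this map, where $j$ is
its Riemannian Jacobian. The image contains $S(x,2^kt)$, so a) follows from the
area formula.

For small $2^k$, work in a chart of a finite atlas and substitute $x_0+2^kz$ for
the coordinate. After distances are divided by $2^k$, the metric has
coefficients $g_{ij}(x_0+2^kz)$. These depend smoothly on $\pi=(x_0,2^k)$, up to
$2^k=0$. The geodesic flows therefore form one contact family.

The Riemannian and Euclidean area elements of the front differ by a smooth
positive factor, because its tangent vectors lie in $\eta^\perp$. So, for
$|z|\leq1$ and $t\in[1,2]$, the measures $\nu_{k,t,x}$ are those of an operator
$A_t$. Their masses are bounded, and Lemma~\ref{lem:chart} applies uniformly.

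Cover $M$ by such rescaled unit balls, whose fixed dilates have bounded overlap.
Summing $p$-th powers gives b) and c). Only finitely many values of $k$ are
left. For these, use a finite partition of unity in $(x,\omega,t)$, with
separate charts for $x$ and $y$.

\subsection{Case of the group $N$}

We use the notation of Section~\ref{sec:two}, with $(\beta,\kappa)$ attached to
$k$. Let $\gamma_t(\omega)$ be the position at time $t$ of the trajectory of $H$
issued from $(0,\omega)$, where $\omega\in\Sph$. Let $\eta$ be the Euclidean
direction of its covector. Since $\eta\cdot\partial_\omega\gamma=0$ and
$\eta\cdot\partial_t\gamma=H(\gamma,\eta)$, we have
\begin{equation}\label{eq:j}
j_t(\omega):=|\det(\partial_t\gamma,\partial_\omega\gamma)|
=H(\gamma,\eta)\,\Jac .
\end{equation}

Choose a smooth function $\chi_0:\R\to[0,1]$, equal to $0$ below $c_1/2$ and to
$1$ above $c_1$. For $\varrho\in L^1(\Sph)$, define a measure on $N$ by
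\[
\int f\,d\nu^\varrho_{k,t}=\int_{\Sph}f\big(\delta_k\gamma_t(\omega)\big)\,
\varrho(\omega)\,\chi_0\big(H(0,\omega)\big)\,j_t(\omega)\,d\omega .
\]
The parameters $(\beta,\kappa,t,\omega)$ with $\beta,\kappa\in[0,1]$,
$t\in[1,2]$ and $H(0,\omega)\geq c_1/2$ form a compact set, near which the flow
is smooth. On this set $j_t\lesssim1$ and $H(\gamma,\eta)\approx1$. In
particular, in total variation,
\begin{equation}\label{eq:tv}
\|\nu^\varrho_{k,t}\|\lesssim\|\varrho\|_1 .
\end{equation}

\begin{lem}[Description of $\sigma_r$]\label{lem:sigma}
For $k\in\Z$ and $t\in[1,2]$, there are a Borel set $D=D_{k,t}\subset\Sph$ and a
number $0<C_{k,t}\lesssim1$ such that
\[
\sigma_{2^kt}=C_{k,t}\ \nu_{k,t}^{\mathbf 1_D}.
\]
The functions $\mathbf 1_{D_{k,t}}$ with $k\geq0$ form a relatively compact
subset of $L^1(\Sph)$.
\end{lem}

\begin{proof}
Let $S$ be the $d_k$-sphere with centre $0$ and radius $t$. For each point of
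$S$, the directions $\omega$ of the minimizing geodesics reaching it form a
non-empty compact set. Select the first in lexicographic order, and let $D$ be
the set of selected directions. Then $\gamma_t:D\to S$ is a bijection. By
Corollary~\ref{cor:geom}.c), $\chi_0(H(0,\omega))=1$ on $D$.

By the Gauss lemma, the Riemannian Jacobian of $\gamma_t$ is
$\kappa^{-\dim\Zc}j_t$. The area formula now gives the stated identity, with
$C_{k,t}^{-1}=\int_Dj_t$.

By \eqref{eq:j}, this integral is comparable to the Euclidean area of $S$. Every
ray from $0$ meets $S$, and $S$ avoids a fixed open ball around $0$, by
Corollary~\ref{cor:geom}.a). The radial projection of $S$ onto the boundary of
that ball is surjective and $1$-Lipschitz. So $\int_Dj_t\gtrsim1$.

For the last assertion, take $\beta=1$. The proofs of Lemma~\ref{lem:vert} and
Corollary~\ref{cor:geom}, and the definition of $D$, are valid for all
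$\kappa\in(0,1]$. Let $\Exp_\kappa(\xi)$ be the position at time $1$ of the
trajectory of $H^2/2$ issued from $(0,\xi)$. As $H^2$ is a polynomial, this map
is real analytic in $(\kappa,\xi)\in\R\times\R^n$. We have
$\gamma_t(\omega)=\Exp_\kappa(t\omega/H(0,\omega))$.

By Corollary~\ref{cor:geom}, the geodesic with direction $\omega$ minimizes on
$[0,t]$ if and only if $H(0,\omega)\geq c_1$ and there is no $\xi$ with
\[
|\xi|\leq2+C_1,\qquad H(0,\xi)<t,\qquad\Exp_\kappa(\xi)=\gamma_t(\omega).
\]
These conditions involve $\Exp$ only on a compact set. Hence the sets $D$,
indexed by $(\kappa,t)$, form a family definable in $\R_{\rm an}$.
Lemma~\ref{lem:tame} concludes the proof.
\end{proof}

Let $\nu_{k,t,x}$ be the left translate by $x$ of $\nu^1_{k,t}$. The conditions
on mass and support hold, and Lemma~\ref{lem:sigma} gives a). Properties b) and
c) are the case $\varrho=1$ of the next lemma.

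\begin{lem}[Smooth weights]\label{lem:weights}
Let $\varrho\in C^\infty(\Sph)$. The operators
\[
g\longmapsto\sup_{1\leq t\leq2}\Big|\int g(xy)\,d\nu^\varrho_{k,t}(y)\Big|
\]
satisfy b) and c) of Proposition~\ref{prop:one}, with constants depending on
$\varrho$ but not on $k$.
\end{lem}

\begin{proof}
The flows of $H$ on $\{H>0\}$ form a contact family with parameter
$\pi=(\beta,\kappa)$. Left translations of $N_\beta$ commute with these flows.
They act smoothly on the directions of covectors, and they have Jacobian $1$.

By \eqref{eq:j}, there is therefore a single amplitude $a\in C_c^\infty$ such
that, for all $k$, $x_0\in N$, $|z|\leq1$ and $t\in[1,2]$,
\[
\int g\big(x_0\,\delta_k(z)\,y\big)\,d\nu^\varrho_{k,t}(y)=A_tg_{x_0}(z),
\qquad g_{x_0}=g(x_0\,\delta_k\,\cdot).
\]
If $g$ cancels at scale $\rho$, then $g_{x_0}$ cancels at scale $2^{-k}\rho$ for
the distance $d_k$. By Corollary~\ref{cor:geom}.a), Lemma~\ref{lem:chart} applies
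with a fixed ball $O$ and $\phi=1$. Raise its estimates to the power $p$ and
integrate over $x_0\in N$. Since $N$ is unimodular, we obtain b) and c).
\end{proof}

Proposition~\ref{prop:one} is now proved in both cases.

\section{Optimality of the exponent}\label{sec:sharp}

We use Stein's example \cite{St}. For a small $r_0>0$, let
\[
\Psi(r)=\frac{r^{1-n}}{\log(1/r)}\ \mathbf 1_{(0,r_0)}(r).
\]
For a fixed $z\in M$, the function $f=\Psi(d(\cdot,z))$ belongs to $L^p$ for all
$p\leq n/(n-1)$. Its integral over any smooth hypersurface through $z$ is
infinite.

If $x\neq z$ is not in the cut locus of $z$, then $S(x,d(x,z))$ is such a
hypersurface near $z$. The cut locus has measure zero, so $\Ac f=\infty$ almost
everywhere. This completes the proofs of Theorem~\ref{thm:N}.a) and
Theorem~\ref{thm:M}.

\chapter{The ergodic theorem}\label{ch:erg}

It remains to prove parts b) and c) of Theorem~\ref{thm:N}. We keep the notation
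of Lemmas~\ref{lem:sigma} and~\ref{lem:weights}.

\section{Maximal inequality}

For $\varpi\in\Omega$, put $f_\varpi(x)=F(x^{-1}\varpi)$. Then
\[
\nu F(x^{-1}\varpi)=\int f_\varpi(xy)\,d\nu(y).
\]
Apply Theorem~\ref{thm:N}.a) to $f_\varpi\mathbf 1_{B(e,2R)}$, and integrate over
$x\in B(e,R)$ and $\varpi\in\Omega$. We obtain
\[
|B(e,R)|\ \big\|\sup_{r\leq R}\sigma_r|F|\,\big\|_p^p
\leq C\,|B(e,2R)|\ \|F\|_p^p .
\]
As $N$ is doubling, we may let $R\to\infty$. This is the maximal inequality.

\section{Convergence}

Call \emph{coboundary} a function $F(\varpi)=F_0(z^{-1}\varpi)-F_0(\varpi)$,
where $z\in N$ and $F_0$ is bounded.

\begin{prop}[Coboundaries]\label{prop:cob}
If $F$ is a coboundary, then $\sigma_rF\to0$ almost everywhere as $r\to\infty$.
\end{prop}

Assume this for the moment. Let $F$ be bounded and invariant as an element of
$L^p$. For almost every $\varpi$, the function $f_\varpi$ is almost everywhere
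constant. By Section~\ref{sec:conv} and Fubini's theorem, almost every $\varpi$
satisfies $\sigma_rF(\varpi)=F(\varpi)$ for all $r$.

Coboundaries and bounded invariant functions together span a dense subspace of
$L^p(\Omega)$. Indeed, an element of $L^{p'}$ which annihilates the former is
invariant, and it vanishes if it also annihilates the latter. On this subspace,
$\sigma_rF$ converges almost everywhere to the conditional expectation. The
maximal inequality extends this to all of $L^p$, and dominated convergence gives
convergence in norm. This proves Theorem~\ref{thm:N}.b).

\begin{proof}[Proof of Proposition~\ref{prop:cob}]
First let $\varrho\in C^\infty(\Sph)$. Take $R\geq2^{k+1}+d(e,z)$, and put
\[
g_0(x)=F_0(x^{-1}\varpi)\,\mathbf 1_{B(e,2R)}(x),\qquad g(x)=g_0(xz)-g_0(x).
\]
The function $g$ cancels at scale $d(e,z)$, and it coincides with $f_\varpi$ on
$B(e,R+2^{k+1})$. Apply Lemma~\ref{lem:weights} with $p=2$, and transfer as in
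the previous section. For some $s>0$, this gives
\[
\Big\|\sup_{1\leq t\leq2}|\nu_{k,t}^\varrho F|\Big\|_{L^2(\Omega)}
\leq C(\varrho,z)\,2^{-sk}\sup|F_0| .
\]
The right side is summable over $k\geq0$. Hence
$\sup_t|\nu_{k,t}^\varrho F|\to0$ almost everywhere as $k\to\infty$.

Now let $\eps>0$. By Lemma~\ref{lem:sigma}, there are smooth functions
$\varrho_1,\dots,\varrho_L$ such that each $\mathbf 1_{D_{k,t}}$, $k\geq0$, is
within $\eps$ of one of them in $L^1$. By the same lemma and \eqref{eq:tv},
\[
\sup_{1\leq t\leq2}|\sigma_{2^kt}F|\leq
C\max_l\sup_{1\leq t\leq2}|\nu_{k,t}^{\varrho_l}F|+C\eps\sup|F|,
\]
where $C$ does not depend on $\eps$. Thus
$\limsup_{r\to\infty}|\sigma_rF|\leq C\eps\sup|F|$ almost everywhere. Let $\eps$
tend to $0$ along a sequence.
\end{proof}

\section{Divergence at the critical exponent}

Let $\Omega$ be the space of locally finite subsets of $N$, with the law of the
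Poisson process whose intensity is Haar measure. The group acts by left
translations. With $\Psi$ as in Section~\ref{sec:sharp}, put
\[
F(\varpi)=\sum_{z\in\varpi}\Psi(d(e,z)),\qquad\text{so that}\qquad
F(y^{-1}\varpi)=\sum_{z\in\varpi}\Psi(d(y,z)).
\]
The number of points of $\varpi$ in $B(e,r_0)$ has moments of all orders. Given
this number, the points are independent and uniformly distributed. By
Minkowski's inequality, $F\in L^{n/(n-1)}(\Omega)$.

Almost surely, $\varpi$ is unbounded and avoids both $e$ and the cut locus of
$e$. By Section~\ref{sec:sharp}, we then have $\sigma_rF(\varpi)=\infty$ for
every $r=d(e,z)$ with $z\in\varpi$. This proves Theorem~\ref{thm:N}.c).

\chapter{Appendix}

The first lemma was used for the weights $w$ and $\tilde w$, and the second for
the sets $D_{k,t}$.

\section{Variation of a smooth function near its zeros}

\begin{lem}\label{lem:yomdin}
Let $g:\R^m\to\R$ have bounded derivatives of all orders, and let $\mu\geq1$ and
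$\eps>0$. For every ball $B$ of radius $\rho\lesssim1$,
\[
\int_B\frac{\mu|\nabla g|}{(1+\mu|g|)^2}\lesssim_\eps\mu^\eps\rho^{m-1}.
\]
The constant depends on $g$ only through bounds for finitely many derivatives.
\end{lem}

\begin{proof}
Bound $|\nabla g|$ by $\sum|\partial_ig|$, and integrate the $i$-th term first in
the $i$-th variable. This reduces the lemma to the case $m=1$.

Cut the interval into $O(\mu^\eps)$ intervals of length at most $\mu^{-\eps}$.
On each of them, let $P$ be a Taylor polynomial of $g$ of order $L\geq1/\eps$.
Then $|g-P|+|g'-P'|\lesssim1/\mu$. The integrand is therefore at most a constant
times
\[
1+\frac{\mu|P'|}{(1+\mu|P|)^2}.
\]
The polynomial $P$ has at most $L$ intervals of monotonicity. On each of them,
the last fraction has integral at most $2$.
\end{proof}

\section{Definable families}

A set is \emph{definable in $\R_{\rm an}$} if it is described by a first-order
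formula over the ordered field $\R$ which may also involve real analytic
functions restricted to compact boxes. This structure is o-minimal, as a
consequence of Gabrielov's theorem \cite{vdD1}. In an o-minimal structure, the
members of a definable family have a uniformly bounded number of connected
components \cite[Chapter~3]{vdD2}.

\begin{lem}\label{lem:tame}
The indicator functions of a definable family of subsets of $\Sph$ form a
relatively compact subset of $L^1(\Sph)$.
\end{lem}

\begin{proof}
Central projection onto the faces of a cube reduces the statement to a definable
family of subsets $D$ of $[-1,1]^m$. Each line parallel to an axis meets $D$ in a
bounded number of points and intervals. Hence
$\|\mathbf 1_D(\cdot+z)-\mathbf 1_D\|_1\lesssim|z|$, uniformly in $D$. The
Kolmogorov--Riesz criterion applies.
\end{proof}

\end{document}
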